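\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\stsys}{\operatorname{stsys}}
\newcommand{\Karea}{\operatorname{K-area}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The K-area of non-spin manifolds]{The K-area of non-spin manifolds with positive scalar curvature}
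\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Gromov's K-area inequality is false without a spin hypothesis, in every even dimension $n\ge4$. For even $n\ge6$, a closed oriented $n$-manifold of positive scalar curvature carries metrics with $\scal\ge1$ and arbitrarily large K-area if and only if its universal cover is not spin.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Mikhail Gromov in \cite{G96} measured the size of a Riemannian manifold by how small the curvature of a bundle with a nonzero Chern number can be. He called the resulting invariant the K-area. Using twisted Dirac operators as in \cite{GL83}, he proved that a closed spin manifold with $\scal\ge1$ has K-area bounded by a dimensional constant. Index theory on open manifolds and on manifolds with boundary, developed in \cite{APS}, \cite{Callias}, \cite{GL83}, \cite{Shi} and elsewhere, has carried estimates of this kind far beyond closed manifolds. See for example \cite{CZ}, \cite{BH}, \cite{Shi2}, \cite{Chow}. Callias-type operators are among the main tools in these developments, and a spin structure, at least on a covering, is always present.

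In this paper we decide whether the spin hypothesis belongs to the K-area inequality or only to its proof. For many results that concern distances, it belongs only to the proof. The obstruction from enlargeability holds without it in all dimensions \cite{BZ}. So do the recent theorems that positive scalar curvature forces rational inessentiality \cite{OAI1} and bounds the Urysohn width in codimension two \cite{OAI2}. For results that concern areas, the Dirac operator has remained the only general method, and the role of the spin hypothesis is a long-standing question of Gromov (see \cite{G96}, \cite{G4}). Since manifolds of infinite K-area are rationally essential \cite{Hanke}, it follows from \cite{OAI1} that every closed oriented manifold of positive scalar curvature has finite K-area. One might therefore expect the uniform bound to hold in general as well.

We prove that it does not. We construct $4$-manifolds with $\scal\ge1$ carrying a line bundle with $c_1^2=1$ and arbitrarily small curvature. In even dimensions $n\ge6$ we show that the inequality fails on \emph{every} closed oriented manifold of positive scalar curvature whose universal cover is not spin. So the hypothesis under which the Dirac operator is available is exactly the hypothesis under which the inequality is true. We obtain similar dichotomies for line bundles and for the stable $2$-systole, and we construct complete manifolds with $\scal\ge1$ and infinite K-area.

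Two known ideas enter the proof. The first is that closing off a circle factor can create positive scalar curvature. This is the mechanism of Witten's Kaluza--Klein bubble \cite{Witten}, \cite{BrillHorowitz}, and of the invariant metrics of B\'erard-Bergery \cite{BB} and Wiemeler \cite{Wiemeler}. The second is the surgery and bordism method of Gromov and Lawson \cite{GL80}. The new step is to close off a different circle at each point of a net in the base of a torus fibration. The circle is chosen by Diophantine approximation so that the bundle has almost trivial holonomy along it.

Section \ref{S:setting} fixes the notation. Section \ref{S:prelim} recalls the K-area inequality and some facts about bordism, and proves a surgery theorem for manifolds with bundles. The main result, Theorem \ref{T:main}, is stated in Section \ref{S:main} together with its consequences. Section \ref{S:proof} contains its proof.

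\section{Manifolds with bundles of small curvature}\label{S:setting}

This section collects the definitions.

\subsection{Setting}\label{SS:setting}

Manifolds are smooth and oriented. Unless stated otherwise they are closed, and they need not be connected. Vector bundles are complex and Hermitian, and connections are unitary. We write $\scal_g$ for the scalar curvature of a metric $g$.

Let $E$ be a bundle with connection over $(X,g)$, with curvature $R^E$. We set
\[
\|R^E\|\;:=\;\sup|R^E(u,v)|,
\]
where $(u,v)$ runs over all orthonormal pairs of tangent vectors and $|\cdot|$ is the operator norm. Replacing $g$ by $\lambda^2g$ divides both $\scal_g$ and $\|R^E\|$ by $\lambda^2$. Pulling back by a $\lambda$-Lipschitz map multiplies $\|R^E\|$ by at most $\lambda^2$.

\subsection{The K-area}\label{SS:Karea}

If $X$ has even dimension, its \emph{K-area} is
\[
\Karea(X,g)\;:=\;\sup\|R^E\|^{-1},
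\]
the supremum over all bundles with connection that have some nonzero Chern number. On a noncompact manifold one uses bundles that are trivialized, together with their connections, outside a compact set.

\subsection{Flexible bordism classes}\label{SS:flexible}

\begin{definition}\label{D:structure}
Let $\eps>0$. An \emph{$\eps$-structure} on a pair $(X,E)$ consists of a metric $g$ on $X$ and a connection on $E$ such that
\[
\scal_g>1\qquad\mbox{and}\qquad\|R^E\|<\eps.
\]
\end{definition}

By scaling, an $\eps$-structure exists as soon as there are a metric and a connection with $\|R^E\|<\eps\min\scal_g$.

We write $\Omega_n(K)$ for the oriented bordism group of a space $K$, and $\Omega_n$ for that of a point. For $G=U(1)$ or $G=SU(m)$, elements of $\Omega_n(BG)$ are represented by pairs $(X,E)$.

\begin{definition}\label{D:flexible}
A class in $\Omega_n(BG)$ is \emph{flexible} if for every $\eps>0$ it has a representative with an $\eps$-structure.
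\end{definition}

The representative may depend on $\eps$. Disjoint union and reversal of orientation show that the flexible classes form a subgroup.

\section{Preliminary results}\label{S:prelim}

We first recall the estimates given by the Dirac operator. We then turn to the topological tools.

\subsection{The K-area inequality}\label{SS:inequality}

\begin{theorem}[Gromov \cite{G96}, \cite{G4}]\label{T:Gromov}
For each even $n$ there is a constant $c_n$ with the following property. If $X^n$ is connected, its universal cover is spin, and $\scal_g\ge1$, then $\Karea(X,g)\le c_n$.
\end{theorem}

\begin{remark}
We recall the argument. If $E$ has a nonzero Chern number, then $\int_X\hat A(X)\ch(E')\ne0$ for a bundle $E'$ associated to $E$ with $\|R^{E'}\|\le C(n)\|R^E\|$. The Dirac operator twisted by $E'$ then has a kernel. If $X$ itself is not spin, one works on the universal cover and uses the $L^2$-index theorem \cite{Atiyah}. The Lichnerowicz formula now bounds $\|R^{E'}\|$ from below.
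\end{remark}

\subsection{Line bundles on spin$^c$ manifolds}\label{SS:spinc}

For line bundles a well-known variant is available.

\begin{proposition}\label{P:spinc}
There is $\eps_m>0$ with the following property. Let $L$ be a line bundle over $X^{2m}$, and let $x=c_1(L)$. If $\int_Xx^m\ne0$ and $w_2(X)\in\{0,\,x\bmod2\}$, then $(X,L)$ has no $\eps_m$-structure.
\end{proposition}

\begin{proof}
Choose $j\in\{0,1\}$ with $w_2(X)=jx\bmod2$. For each integer $k$ there is a spin$^c$ structure with determinant $L^{2k+j}$. Its Dirac operator $D$ has index $\int_X\hat A(X)e^{(k+j/2)x}$. This is a polynomial of degree $m$ in $k$, so it is nonzero for some $k\in\{0,\dots,m\}$. For this $k$ the Lichnerowicz formula \cite[Appendix D]{LM} gives
\[
D^2\;\ge\;\tfrac14\min\scal_g-C(m)\|R^L\|,
\]
and the right-hand side cannot be positive.
\end{proof}

\subsection{Oriented bordism}\label{SS:bordism}

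We need three classical facts. The first two can be found in \cite{CF}, and the third is due to Gromov and Lawson \cite{GL80}.

\begin{proposition}\label{P:bordism}
\begin{enumerate}
\item $\Omega_*(BU(1))$ is a free $\Omega_*$-module with basis $[\CP^k,\mathcal O(1)]$, $k\ge0$.
\item If the fundamental classes of some elements of $\Omega_*(K)$ span $H_*(K;\QQ)$, then these elements generate $\Omega_*(K)\otimes\QQ$ over $\Omega_*\otimes\QQ$.
\item For $j>0$, every class in $\Omega_j$ has a representative of positive scalar curvature.
\end{enumerate}
\end{proposition}

The next statement is the topological step in the bordism theorem for positive scalar curvature. See \cite{GL80} and the proofs of \cite[Theorem 2.13]{Rosenberg} and \cite[Theorem 1.5]{EF}.

\begin{theorem}\label{T:handles}
Let $X$ be connected of dimension $n\ge5$, and let $u:X\to K$ be a map to a connected CW complex. Suppose that $(TX,u):X\to BSO\times K$ is bijective on $\pi_1$ and surjective on $\pi_2$. If $[X_0,u_0]=[X,u]$ in $\Omega_n(K)$, then there is a bordism over $K$ from $(X_0,u_0)$ to $(X,u)$ which is built from $X_0\times[0,1]$ by attaching handles of index at most $n-2$.
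\end{theorem}

\subsection{The surgery theorem with bundles}\label{SS:surgery}

We now check that the construction of \cite{GL80} is compatible with a bound on the curvature of a bundle.

\begin{theorem}\label{T:surgery}
Let $W$ be a bordism from $X_0^n$ to $X_1^n$, built from $X_0\times[0,1]$ by attaching handles of index at most $n-2$. Let $E$ be a bundle over $W$. If $(X_0,E|_{X_0})$ has an $\eps$-structure, then so does $(X_1,E|_{X_1})$.
\end{theorem}

\begin{proof}
It suffices to treat one handle. A $0$-handle adds a sphere with a trivial bundle, which causes no difficulty. So let the handle be $D^{p+1}\times D^q$ with $p\ge0$, $q\ge3$ and $p+q=n$. Let $(g,\nabla)$ be the given structure and $S\subset X_0$ the attaching sphere. We may assume that the attaching map is the normal exponential map in an orthonormal framing. Let $r$ be the distance from $S$ and $\pi$ the nearest point projection onto $S$.

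\smallskip
\emph{Step 1. The connection near $S$.} Identify $E$ near $S$ with $\pi^*(E|_S)$ by parallel transport along normal geodesics. Then $\nabla=\nabla_0+a$, where $\nabla_0=\pi^*(\nabla|_S)$ and $|a|\le Cr$. Given $\delta>0$, choose a logarithmic cutoff function $\chi(r)$ with values in $[0,1]$ which vanishes near $S$, equals $1$ for $r\ge\delta$, and satisfies $|d\chi|\le\delta/r$. The curvature of $\nabla_0+\chi a$ is
\[
(1-\chi)R^{\nabla_0}+\chi R^\nabla+d\chi\wedge a-\chi(1-\chi)\,a\wedge a.
\]
Since $\pi$ is $(1+O(r))$-Lipschitz, its norm is at most $\|R^\nabla\|+O(\delta)$. Thus we may assume that $\nabla=\nabla_0$ near $S$.

\smallskip
\emph{Step 2. The core of the handle.} Extend $\nabla|_S$ to a connection over $D^{p+1}$ which is pulled back from $S$ on a collar. Choose a metric on $D^{p+1}$ which is a product over $g|_S$ on this collar. Multiply it by a function which is at least $1$, equals $1$ near the boundary, and is very large outside the collar. We obtain a metric $g_D$ for which the curvature of the connection has norm less than $\eps$.

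\smallskip
\emph{Step 3. The neck.} As in \cite{GL80} and \cite[Section 3]{RS}, consider the hypersurface of $X_0\times\RR$ on which $(r,z)$ lies on a plane curve, where $z$ is the coordinate on $\RR$. Parametrize the curve by arclength, with $r'=-\cos\theta$, $z'=\sin\theta$ and $\kappa=\theta'\ge0$, where $0\le\theta\le\pi/2$. The distance tube of radius $r$ has $q-1$ principal curvatures $\lambda_i=1/r+O(1)$, and its other principal curvatures are bounded. For small $r$, the Gauss equation gives
\begin{align*}
\scal&\;=\;\scal_g+\sin^2\theta\Big(\sum_{i\ne j}\lambda_i\lambda_j-2\Ric(\partial_r,\partial_r)\Big)-2\kappa\sin\theta\sum_i\lambda_i\\
&\;\ge\;\scal_g+(q-1)\frac{\sin\theta}{r}\Big(\frac{\sin\theta}{2r}-3\kappa\Big).
\end{align*}
Start at a small radius with $\theta=0$ and $z=0$. Make an initial bend which is so slight that $\scal$ stays greater than $1$. After that nothing is lost as long as $\kappa\le\sin\theta/(6r)$. When equality holds, $r^{1/6}\sin\theta$ is constant. Hence we can reach $\theta=\pi/2$ at a positive radius $\rho$, letting $\kappa$ decrease smoothly to zero at the end. The radius $\rho$ can be made arbitrarily small.

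The hypersurface has $\scal>1$. It ends in a cylinder over the tube $\{r=\rho\}\cong S\times S^{q-1}$ with its induced metric $g_\rho$. Its projection to $X_0$ is $1$-Lipschitz, so the pullback of $\nabla$ has curvature less than $\eps$. On the cylindrical end this connection is pulled back from $S$.

\smallskip
\emph{Step 4. The cap.} Let $\hat g_\rho=g|_S+\rho^2g_{S^{q-1}}$. After scaling by $\rho^{-2}$, the metrics $g_\rho$ and $\hat g_\rho$ differ by $O(\rho)$ in $C^2$. Interpolate between them by a convex combination along a cylinder of length $\rho$. For small $\rho$ this cylinder has $\scal\ge\rho^{-2}$, because $(q-1)(q-2)\ge2$. Its projection to $S$ is $(1+O(\rho))$-Lipschitz, and we give it the connection pulled back from $S$.

Finally attach $D^{p+1}\times S^{q-1}$ with the metric $g_D+\rho^2g_{S^{q-1}}$ and the connection pulled back from $D^{p+1}$. For small $\rho$ we have an $\eps$-structure on $X_1$. The bundle is $E|_{X_1}$, since $E$ is isomorphic over the handle to the pullback of its restriction to the core.
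\end{proof}

\section{Bundles of small curvature on non-spin manifolds}\label{S:main}

\subsection{The main theorem}\label{SS:main}

A class $x\in H^2(X;\ZZ)$ is called \emph{primitive} if it maps $H_2(X;\ZZ)$ onto $\ZZ$.

\begin{theorem}\label{T:main}
\begin{enumerate}
\item For every $m\ge2$ and every $\eps>0$ there are a connected manifold $M^{2m}$ and a line bundle $L$ with $\int_Mc_1(L)^m=1$ such that $(M,L)$ has an $\eps$-structure.
\item Let $X$ be connected of dimension $2m\ge6$. Suppose that $X$ admits a metric of positive scalar curvature and that its universal cover is not spin. Then there is a bundle $E$ with $\int_Xc_m(E)\ne0$ such that $(X,E)$ has an $\eps$-structure for every $\eps>0$.
\item Let $X$ be simply connected of dimension $n\ge5$, and let $L$ be a line bundle whose class $x=c_1(L)$ is primitive. If $w_2(X)\notin\{0,\,x\bmod2\}$, then $(X,L)$ has an $\eps$-structure for every $\eps>0$.
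\end{enumerate}
\end{theorem}

\begin{remark}
The manifolds in (1) can be taken simply connected, also for $m=2$. Indeed, Theorem \ref{T:surgery} allows surgery on circles, and a bundle extends over the trace of such a surgery.
\end{remark}

The proof occupies Section \ref{S:proof}, and its outline is as follows. We view the flat $4$-torus as a bundle of tiny $2$-tori over a huge $2$-torus, so that the Poincar\'e line bundle has small curvature. Every fiber turns out to contain an embedded closed geodesic of length comparable to $1$ along which the holonomy is almost trivial. Over each point of a net in the base we close off such a circle. This creates a definite amount of scalar curvature and does not change the Chern number. Parts (2) and (3) then follow by bordism.

\subsection{Connection between Theorem \ref{T:main} and the K-area inequality}\label{SS:connection}

Part (1) shows that Theorem \ref{T:Gromov} fails without the spin hypothesis in every even dimension $n\ge4$. Part (2) gives a converse to that theorem.

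\begin{corollary}\label{C:dichotomy}
Let $X$ be a closed connected oriented manifold of even dimension $n\ge6$ which admits a metric of positive scalar curvature. Then
\[
\sup\{\Karea(X,g):\scal_g\ge1\}\;<\;\infty
\]
if and only if the universal cover of $X$ is spin.
\end{corollary}

In the same way, part (3) is a converse to Proposition \ref{P:spinc}. If $X^{2m}$ is simply connected, $m\ge3$, and $x=c_1(L)$ is primitive with $x^m\ne0$, then $(X,L)$ has $\eps$-structures for all $\eps$ precisely when $w_2(X)\notin\{0,\,x\bmod2\}$. An example is $S^2\times\CP^2$ with $L=\mathcal O(1)\boxtimes\mathcal O(1)$.

\begin{remark}
Two related questions are not settled here. First, we do not produce area-decreasing maps to the sphere, so the theorem says nothing about the non-spin case of Llarull's theorem \cite{Llarull} for such maps. Second, in dimension $4$ our manifold depends on $\eps$, and we do not know whether a single $4$-manifold suffices.
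\end{remark}

\subsection{The stable $2$-systole}\label{SS:systole}

The \emph{stable $2$-systole} $\stsys_2(X,g)$ is the least stable norm of a class of infinite order in $H_2(X;\ZZ)$.

\begin{corollary}\label{C:systole}
Let $X$ be simply connected of dimension $2m\ge6$. Suppose that $H^2(X;\ZZ)\cong\ZZ$, with a generator $x$ such that $x^m\ne0$. Then $\stsys_2(X,g)$ is bounded on the set of metrics with $\scal_g\ge1$ if and only if $X$ is spin$^c$.
\end{corollary}

\begin{proof}
Let $c_1(L)=x$. The stable norm is dual to the comass norm \cite{Federer}, and the closed forms representing $x$ are exactly the forms $\frac i{2\pi}R^L$. Hence $\stsys_2(X,g)$ is the supremum of $2\pi/\|R^L\|$ over all connections on $L$. Moreover, $X$ is spin$^c$ if and only if $w_2(X)\in\{0,\,x\bmod2\}$. Now apply Proposition \ref{P:spinc} and Theorem \ref{T:main}(3).
\end{proof}

For instance, if $m\ge4$, then $\CP^m\#\big(SU(3)/SO(3)\times S^{2m-5}\big)$ has metrics with $\scal\ge1$ and arbitrarily large stable $2$-systole.

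\subsection{Complete manifolds}\label{SS:complete}

A complete spin manifold with $\scal\ge1$ has finite K-area, by the relative index theorem \cite{GL83}, \cite{G96}. Without the spin hypothesis even this qualitative statement fails.

\begin{corollary}\label{C:complete}
In every even dimension $n\ge4$ there is a complete connected oriented Riemannian manifold with $\scal\ge1$ and infinite K-area.
\end{corollary}

\begin{proof}
For $j=1,2,\dots$, let $(M_j,L_j)$ be given by Theorem \ref{T:main}(1) with $\eps=1/j$. Form the infinite connected sum $M_1\#M_2\#\cdots$ by the construction in the proof of Theorem \ref{T:surgery}, with $p=0$. Use disjoint balls and handles of length at least $1$. The resulting metric is complete and has $\scal>1$. By Step 1, the connection on $L_j$ is trivial near the attaching points. So $L_j$ extends trivially over the other summands, with the same Chern number and with $\|R^{L_j}\|<1/j$.
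\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

Subsections \ref{SS:circles}--\ref{SS:example} construct the $4$-dimensional example. The remaining subsections deduce the theorem from it.

\subsection{Circles with small holonomy}\label{SS:circles}

A vector in $\ZZ^2$ is \emph{primitive} if its coordinates are coprime.

\begin{lemma}\label{L:diophantine}
For every $\eps\in(0,1/2)$ there is $V\ge1$ with the following property. For each $t\in\RR^2$ there is a primitive $v\in\ZZ^2$ such that
\begin{equation}\label{E:diophantine}
V\le|v|\le2V\qquad\mbox{and}\qquad\dist(t\cdot v,\ZZ)\le\eps.
\end{equation}
\end{lemma}

\begin{proof}
Fix an integer $Q\ge1/\eps$. We take for $V$ a prime which is sufficiently large in terms of $Q$ and $\eps$. The vectors $(a,V)$ and $(V,a)$ with $1\le a<V$ are primitive and have the required length. Suppose that none of them satisfies \eqref{E:diophantine}. Then for $i=1,2$ the points $at_i\in\RR/\ZZ$, $1\le a<V$, miss an arc of length $2\eps$.

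By Dirichlet's theorem there is $1\le q_i\le Q$ with $\gamma_i:=\dist(q_it_i,\ZZ)\le\eps$. The points $jq_it_i$, for $1\le j\le(V-1)/Q$, move along the circle in steps of length $\gamma_i$. They miss the arc, so they do not complete a turn. For large $V$ this gives $\gamma_i\le2Q/V$. Hence, modulo $\ZZ^2$,
\[
t\;=\;t_0+\sigma/V,\qquad t_0\in q^{-1}\ZZ^2\cap[0,1)^2,\qquad|\sigma|\le3Q,
\]
where $q=Q!$.

There are finitely many possible $t_0$, and they do not depend on $V$. For each of them fix a basis $v_0,w_0$ of $\ZZ^2$ with $t_0\cdot v_0=0$. Consider the vectors
\[
v\;=\;av_0+qb\,w_0,
\]
where $a,b\in\ZZ$ and $|a|$ is a prime not dividing $qb$. They are primitive and satisfy $t_0\cdot v\in\ZZ$. The ratio of consecutive primes tends to $1$, and of two consecutive values of $b$ at most one is divisible by $a$. Therefore, for large $V$, every point of the disc of radius $2$ is within $\eps/(3Q)$ of one of the vectors $v/V$. Apply this to a point of length $3/2$ orthogonal to $\sigma$. The resulting $v$ has $V\le|v|\le2V$ and
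\[
\dist(t\cdot v,\ZZ)\;\le\;|\sigma\cdot v/V|\;\le\;\eps.\qedhere
\]
\end{proof}

\subsection{Closing off a circle}\label{SS:bubble}

If $g_\Sigma$ is a metric on a surface, with Gauss curvature $K$, and $\psi$ is a positive function on the surface, then
\begin{equation}\label{E:warped}
\scal(g_\Sigma+\psi^2d\theta^2)\;=\;2K-2\,\frac{\Delta\psi}{\psi}.
\end{equation}
Here $\Delta=\operatorname{div}\nabla$. Fix smooth functions $f,h$ on $[0,\infty)$ with the following properties:
\begin{itemize}
\item $f(s)=\frac12\sin2s$ on $[0,\pi/8]$, $f''<0$ on $(0,3)$, and $f$ is constant on $[3,\infty)$;
\item $h=0$ near $0$, $0\le h''\le3$, and $h'=1$ on $[\pi/8,\infty)$.
\end{itemize}
Such an $h$ exists because $3\pi/8>1$. Let $Z=S^1\times\RR^2$, with angle $\alpha$ on $S^1$ and polar coordinates $(s,\theta)$ on $\RR^2$. The formula
\[
g_Z\;=\;e^{2h(s)}(ds^2+d\alpha^2)+f(s)^2d\theta^2
\]
defines a smooth metric on $Z$. Set
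\[
r_0=e^{h(\pi/8)},\qquad r_1=e^{h(3)},\qquad\ell=2\pi f(3).
\]
Note that $r_1=e^{3-\pi/8}r_0>4r_0$.

\begin{lemma}\label{L:bubble}
For $\mu\in[1,2]$, consider the metric $\mu^2g_Z$ and the function $r=\mu e^{h(s)}$ on $Z$.
\begin{enumerate}
\item We have $\scal\ge0$ everywhere. On $\{r\le4r_0\}$ we have $\scal\ge c_1$, where $c_1>0$ does not depend on $\mu$.
\item On $\{r\ge2r_0\}$ the metric is $dr^2+r^2d\alpha^2+\mu^2f^2d\theta^2$.
\item On $\{r\ge2r_1\}$ it is the product of the exterior of a Euclidean disc with a circle of length $\mu\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{E:warped}, $\scal(g_Z)=2e^{-2h}(-h''-f''/f)$. On $[0,\pi/8]$ the bracket is at least $1$, and beyond this interval it equals $-f''/f$. So it is positive for $s<3$ and zero for $s\ge3$. The set $\{r\le4r_0\}$ lies in the compact subset $\{e^h\le4r_0\}$ of $\{s<3\}$, which proves (1). If $r\ge2r_0$, then $s\ge\pi/8$ and $dr=r\,ds$. If $r\ge2r_1$, then $s\ge3$. This proves (2) and (3).
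\end{proof}

Put $d=8r_1$. On the flat torus $\RR^2/d\ZZ^2$, let $r$ be the distance from the origin. Fix an even smooth function $w$ on this torus such that
\begin{equation}\label{E:w}
w=0\quad\mbox{for }r\le2r_0,\qquad\Delta w=-1\quad\mbox{for }r\ge4r_0.
\end{equation}
To find it, solve $\Delta w_0=\varrho-1$, where $\varrho$ is radial, is supported in $\{r<2r_0\}$, and has mean value $1$. Then multiply $w_0$ by a radial cutoff function.

None of the objects in this subsection depends on $\eps$. In the next subsection, $c$ and $C$ denote positive constants which depend only on them and on one fixed cutoff function.

\subsection{The four-dimensional example}\label{SS:example}

\begin{proposition}\label{P:four}
For every $\eps\in(0,1/2)$ there are a connected Riemannian $4$-manifold $M$ and a line bundle $L$ with connection such that
\[
\scal\ge c,\qquad\|R^L\|\le C\eps,\qquad\int_Mc_1(L)^2=1.
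\]
\end{proposition}

\begin{proof}
\emph{Step 1. The flat torus.} Let $V$ be given by Lemma \ref{L:diophantine}, and let $N\ge V/\eps$ be an even integer. Let $B$ and $T$ be two copies of $\RR^2/\ZZ^2$, with coordinates $t$ and $\varphi$. Give $B\times T$ the flat metric
\[
(dN)^2|dt|^2+(\ell/V)^2|d\varphi|^2.
\]
The Poincar\'e bundle $\mathcal L$ is the quotient of $\RR^2\times T\times\CC$ by the action
\[
(t,\varphi,z)\;\longmapsto\;(t+p,\varphi,e^{2\pi i\,p\cdot\varphi}z),\qquad p\in\ZZ^2.
\]
It carries the connection with connection form $-2\pi i\,t\cdot d\varphi$. Its Chern form is
\[
\omega\;=\;dt_1\wedge d\varphi_1+dt_2\wedge d\varphi_2.
\]
We have $|\omega|\le CV/N\le C\eps$. Orient $B\times T$ so that $\int\omega^2=2$.

Let $\mathcal N=N^{-1}\ZZ^2/\ZZ^2\subset B$, and let $r$ be the distance from $\mathcal N$ in $B$. The points of $\mathcal N$ have spacing $d=8r_1$, so the discs of radius $3r_1$ around them are disjoint. We regard $w$ as a periodic function on $B$, so that it satisfies \eqref{E:w}.

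\smallskip
\emph{Step 2. Flattening the connection near $\mathcal N$.} For each $x\in\mathcal N$ choose a primitive vector $v=v_x$ satisfying \eqref{E:diophantine} at $t=x$. Since $v$ is primitive, $x$ has a lift $\tilde x\in\RR^2$ with $|\tilde x\cdot v|\le\eps$. Let $x'$ be the orthogonal projection of $\tilde x$ onto $v^\perp$. Then $|\tilde x-x'|\le\eps/V$.

Use the lift $\tilde x$ to trivialize $\mathcal L$ over the disc $\{r\le3r_1\}$ around $x$, and write
\[
t\cdot d\varphi\;=\;x'\cdot d\varphi+a,\qquad a=(t-x')\cdot d\varphi.
\]
On this disc $|t-\tilde x|\le1/N\le\eps/V$. Since $|d\varphi_i|=V/\ell$, we obtain
\[
|a|\;\le\;2\eps/\ell.
\]
Fix a cutoff function $\chi(r)$ which vanishes for $r\le\frac52r_1$ and equals $1$ near $r=3r_1$. Over each disc, replace $t\cdot d\varphi$ by $x'\cdot d\varphi+\chi a$. This is another connection on $\mathcal L$. Its Chern form $\omega'$ equals $\chi\omega+d\chi\wedge a$ over the discs and $\omega$ elsewhere. Therefore
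\begin{equation}\label{E:omega}
|\omega'|\le C\eps,\qquad\omega'=0\ \mbox{ for }r\le\tfrac52r_1,\qquad\int_{B\times T}\omega'^2=2.
\end{equation}

\smallskip
\emph{Step 3. Closing off the circles.} Fix $x\in\mathcal N$ and put $\mu=|v|/V\in[1,2]$. The circle $\RR v/\ZZ v$ is embedded in $T$ and has length $\mu\ell$. Let $\theta\in\RR/2\pi\ZZ$ be the angle in the direction of $v$, and let $y$ be arclength in the orthogonal direction. Then
\[
T\;=\;(\RR/2\pi\ZZ\times\RR)/\ZZ,
\]
where the generator acts by $(\theta,y)\mapsto(\theta+\theta_0,y+y_0)$ with $y_0\ne0$. The same formula defines a free isometric action of $\ZZ$ on $(Z\times\RR,\,\mu^2g_Z+dy^2)$. Let $Y_x$ be the part of the quotient where $r\le\frac52r_1$.

By Lemma \ref{L:bubble}(3), the part of $Y_x$ where $r\ge2r_1$ is isometric to the part of $B\times T$ over the annulus $2r_1\le r\le\frac52r_1$ around $x$. For every $x$, replace the part of $B\times T$ over the disc $\{r\le\frac52r_1\}$ by $Y_x$. We obtain a closed connected oriented Riemannian manifold $(\hat M,g_0)$.

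Since $x'\cdot v=0$, the form $x'\cdot d\varphi$ is a constant multiple of $dy$. So it extends to a smooth closed form on $Y_x$. Hence $\mathcal L$ and its new connection extend to a line bundle $\hat L$ over $\hat M$ which is flat on each $Y_x$. By \eqref{E:omega},
\[
\|R^{\hat L}\|\le C\eps\qquad\mbox{and}\qquad\int_{\hat M}c_1(\hat L)^2=2.
\]

\smallskip
\emph{Step 4. Strict positivity.} By Lemma \ref{L:bubble}(1), $\scal_{g_0}\ge0$ everywhere, and $\scal_{g_0}\ge c_1$ where $r\le4r_0$. By Lemma \ref{L:bubble}(2), on the region $\{r\ge2r_0\}$ the metric is locally of the form
\[
g_B+\psi^2d\theta^2+dy^2.
\]
Here $g_B$ is the flat metric of $B$ and $\psi$ is a function on $B$, which is constant outside the $Y_x$. Replace $g_B$ by $e^{2\delta w}g_B$, and leave the metric unchanged where $r\le2r_0$. By \eqref{E:warped}, the new metric $g$ satisfies
\[
\scal_g\;=\;e^{-2\delta w}\,(\scal_{g_0}-2\delta\Delta w).
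\]
Choose $\delta>0$ with $4\delta\max|\Delta w|\le c_1$. The bracket is at least $c_1/2$ where $r\le4r_0$, and at least $2\delta$ where $r\ge4r_0$. So $\scal_g\ge c$. The metrics $g$ and $g_0$ are uniformly equivalent, so we still have $\|R^{\hat L}\|\le C\eps$.

\smallskip
\emph{Step 5. Dividing by an involution.} The map $\iota(t,\varphi,z)=(-t,-\varphi,z)$ defines an involution of $\mathcal L$. It preserves the original connection, the metric and the orientation. For $x\ne-x$, make the choices in Step 2 so that $v_{-x}=v_x$ and the lift of $-x$ is $-\tilde x$. Then $\iota$ extends to exchange $Y_x$ and $Y_{-x}$, with their bundles and connections.

The four points of $B$ with $x=-x$ belong to $\mathcal N$, because $N$ is even. At such a point $\tilde x\cdot v\in\frac12\ZZ$. Since $\eps<1/2$, this forces $\tilde x\cdot v=0$ and $x'=\tilde x$. In the chosen trivialization, $\iota$ is given by
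\[
(\tilde x+\eta,\varphi,z)\;\longmapsto\;(\tilde x-\eta,-\varphi,e^{-4\pi i\,\tilde x\cdot\varphi}z).
\]
It preserves $a=\eta\cdot d\varphi$, and hence the new connection. The factor $e^{-4\pi i\,\tilde x\cdot\varphi}$ depends only on $y$. So $\iota$ extends over $Y_x$, acting on the base by $(\alpha,s,\theta,y)\mapsto(\alpha+\pi,s,-\theta,-y)$. This action has no fixed points.

Thus $\iota$ acts freely on $\hat M$. It is an isometry of $g$, because $w$ is even. The quotients $M=\hat M/\iota$ and $L=\hat L/\iota$ have the required properties.
\end{proof}

\begin{remark}\label{R:nonspin}
One can see directly why $\hat M$ is not spin. A spin structure would induce one on the fiber $T$, differing from the translation invariant one by some $\sigma\in(\ZZ/2)^2$. It extends over $Y_x$ only if $\sigma\cdot v_x$ is odd. But at the point $x=\sigma/2$, condition \eqref{E:diophantine} forces $\sigma\cdot v_x$ to be even. Over this point the Dirac operator of the fiber, twisted by $\mathcal L$, has a kernel. So the spin condition forbids the construction at exactly one point of the base, the one that carries the index.
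\end{remark}

\subsection{Higher dimensions}\label{SS:higher}

We prove Theorem \ref{T:main}(1). For $m=2$ it is Proposition \ref{P:four}, after scaling.

Let $m\ge3$, and let $(M,L)$ be a $4$-dimensional example with an $\eps$-structure. Let $P\to M$ be the bundle of lines in $L\oplus\CC^{m-2}$. Let $H\to P$ be the dual of the tautological bundle. The classes $\xi=c_1(H)$ and $x=c_1(L)$ satisfy $\xi^{m-1}+x\,\xi^{m-2}=0$. Hence
\[
\int_P\xi^m\;=\;\int_Px^2\xi^{m-2}\;=\;1.
\]

The bundle $P$ is associated to the unit circle bundle of $L$ by a linear circle action on $\CP^{m-2}$. Give $\CP^{m-2}$ the Fubini--Study metric multiplied by $\eps^{-1}$. The Killing field of the action then has squared length $O(\eps^{-1})$. The connection on $L$ determines a metric on $P$ for which $P\to M$ is a Riemannian submersion with totally geodesic fibers. Its O'Neill tensor satisfies $|A|^2=O(\eps^2\cdot\eps^{-1})$. By O'Neill's formula \cite[Chapter 9]{Besse},
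\[
\scal_P\;\ge\;1-O(\eps).
\]

Give $H$ the connection induced by that of $L$ and by the standard connection on $\mathcal O(1)$. On vertical planes its curvature is a fixed multiple of the Fubini--Study form, and so has norm $O(\eps)$. On horizontal planes it is $R^L$ multiplied by the moment map, which is bounded. It has no mixed components. Thus $\|R^H\|=O(\eps)$, where all implied constants depend only on $m$. As $\eps$ is arbitrary, part (1) follows.

\subsection{Existence of flexible classes}\label{SS:classes}

\begin{lemma}\label{L:U1}
For $n\ge3$, every class in $\Omega_n(BU(1))$ is flexible.
\end{lemma}

\begin{proof}
Let $\Omega'\subset\Omega_n(BU(1))$ be the subgroup generated by the products $[Y]\times[\CP^k,\mathcal O(1)]$ with $\dim Y>0$. By Proposition \ref{P:bordism}(3) we may assume that $Y$ has $\scal>1$. Enlarging $\CP^k$ gives an $\eps$-structure on the product for any $\eps$. So all classes in $\Omega'$ are flexible.

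If $n$ is odd, then $\Omega'$ is the whole group, by Proposition \ref{P:bordism}(1). If $n=2m$, the same result shows that $\Omega'$ is the kernel of the Chern number $\int c_1^m$. Given a class and $\eps>0$, subtract a suitable multiple of the example in Theorem \ref{T:main}(1). The difference lies in $\Omega'$. Hence the class has a representative with an $\eps$-structure.
\end{proof}

\begin{lemma}\label{L:SU}
For $n\ge3$, every class in $\Omega_n(BSU(m))$ has a nonzero multiple which is flexible.
\end{lemma}

\begin{proof}
For $a\in\ZZ^m$ with $\sum a_i=0$, let $\rho_a:BU(1)\to BSU(m)$ be the map corresponding to
\[
L\;\longmapsto\;L^{a_1}\oplus\dots\oplus L^{a_m}.
\]
This operation multiplies the norm of the curvature by $\max|a_i|$. By Lemma \ref{L:U1}, the image of $(\rho_a)_*$ in $\Omega_n(BSU(m))$ consists of flexible classes.

A class in $H^{2k}(BSU(m);\QQ)$ is a symmetric polynomial of degree $k$ on the hyperplane $\sum a_i=0$. Its value on $(\rho_a)_*[\CP^k]$ is its value at the point $a$. A polynomial that vanishes at all integer points of the hyperplane is zero. So the classes $(\rho_a)_*[\CP^k]$ span $H_*(BSU(m);\QQ)$. By Proposition \ref{P:bordism}(2), the images of the maps $(\rho_a)_*$ span $\Omega_n(BSU(m))\otimes\QQ$.
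\end{proof}

\subsection{Applying the surgery theorem}\label{SS:apply}

We first prove Theorem \ref{T:main}(3). The hypotheses say that $x$ maps $H_2(X;\ZZ)=\pi_2(X)$ onto $\ZZ$, and that $w_2(X)$ does not vanish on the kernel of $x$. Therefore
\[
(w_2,x):\;\pi_2(X)\;\longrightarrow\;\pi_2\big(BSO\times BU(1)\big)=\ZZ/2\oplus\ZZ
\]
is onto. By Lemma \ref{L:U1}, $(X,L)$ is bordant to a pair with an $\eps$-structure. Theorems \ref{T:handles} and \ref{T:surgery} transfer this structure to $(X,L)$.

It remains to prove Theorem \ref{T:main}(2). Let $n=2m$ and $\Gamma=\pi_1(X)$. The group $\pi_n(BSU(m))$ is infinite cyclic, and $c_m$ is injective on it. The natural map from this group to $\Omega_n(BSU(m))$ is a homomorphism. By Lemma \ref{L:SU}, there is an $SU(m)$-bundle $E_0$ over $S^n$ such that $c_m(E_0)\ne0$ and $[S^n,E_0]$ is flexible. Let $E$ be the bundle over $X=X\#S^n$ which is trivial over the first summand and equals $E_0$ over the second. Then $\int_Xc_m(E)\ne0$.

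Put $K=B\Gamma\times BSU(m)$, and let $u:X\to K$ classify the universal cover and $E$. Given $\eps>0$, choose a representative $(M',E')$ of $[S^n,E_0]$ with an $\eps$-structure. Then $(X,u)$ is bordant over $K$ to the disjoint union
\[
X_0\;=\;(X,\CC^m)\sqcup(M',E'),
\]
where $X$ maps to $B\Gamma$ as before and $M'$ maps to a point of $B\Gamma$. The first piece has an $\eps$-structure, given by a rescaled metric of positive scalar curvature and the trivial connection. So $X_0$ has one.

The map $X\to BSO\times K$ is bijective on $\pi_1$. Moreover $\pi_2(BSO\times K)=\ZZ/2$, and $\pi_2(X)$ maps onto this group because the universal cover of $X$ is not spin. Theorems \ref{T:handles} and \ref{T:surgery} now give an $\eps$-structure on $(X,E)$. This finishes the proof of Theorem \ref{T:main}.

\end{document}
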